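\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bh}{\mathbf{h}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Line kinks in two space dimensions]
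{Asymptotic stability and phase shifts of line kinks in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{sine-Gordon equation, $\phi^4$ model, line kink, phase shift}
\subjclass[2020]{Primary 35B35, 35L71; Secondary 35B40, 35C08}
\begin{abstract}
A kink of a scalar field equation on the line defines a line kink on the
plane. We prove that the line kink of the sine-Gordon equation on $\R^2$ is
asymptotically stable under small smooth compactly supported perturbations:
the solution stays uniformly close to the kink and converges to a translate
of it inside the light cone. For every double well potential, including that
of the $\phi^4$ model, and every small perturbation of finite energy, we show
that the local phase shift is given by d'Alembert's formula up to a quadratic
error which is uniform in space and time.
\end{abstract}

\maketitle
\tableofcontents

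\section{Introduction}
\label{sec:intro}
The scalar field equation
\begin{equation}
\label{eq:NLW}
\pd_t^2\phi-\pd_x^2\phi-\pd_y^2\phi+W'(\phi)=0
\quad\text{for $t>0$ and $(x,y)\in\R^2$}
\end{equation}
describes the motion of domain walls in the plane. The basic examples are the
sine-Gordon equation, with $W(\phi)=1-\cos\phi$, and the $\phi^4$ model, with
$W(\phi)=\frac14(1-\phi^2)^2$. Throughout the paper we assume the following.
\begin{itemize}
\item[(W)] $W\in C^\infty(\R)$ is nonnegative, and each of its derivatives
grows at most polynomially. There are $a_-<a_+$ such that $W(a_\pm)=0$,
$W''(a_\pm)>0$ and $W>0$ on $(a_-,a_+)$.
\end{itemize}
Let $K$ be a solution of
$$K'=\sqrt{2W(K)}\,,\quad K(\pm\infty)=a_\pm\,,
\quad\text{and let}\quad M=\int_\R K'(x)^2\,dx\,.$$
Then $K(x)$ is a stationary solution of \eqref{eq:NLW}, called a line kink.
We study solutions with initial data
\begin{equation}
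\label{eq:data}
\phi(0,x,y)=K(x)+f_0(x,y)\,,\quad \pd_t\phi(0,x,y)=f_1(x,y)\,.
\end{equation}

In one space dimension, orbital stability of kinks goes back to Henry, Perez
and Wreszinski \cite{HPW}. For asymptotic stability, see \cite{KMM} for odd
perturbations of the $\phi^4$ kink, \cite{KMMV} for a class of general
potentials, and \cite{LS,CL} for the sine-Gordon kink. In three space
dimensions, Cuccagna \cite{Cu} proved that the planar $\phi^4$ kink is
asymptotically stable under compactly supported perturbations. Curved
interfaces follow timelike minimal surfaces in a scaling limit, on bounded
intervals of rescaled time \cite{Je}. Planar fronts of parabolic equations are
treated in \cite{Xin,Ka,dRvW}.

As far as we know, asymptotic stability of line kinks in two space dimensions
has not been proved for any potential. The difficulty is that the position
$h(t,y)$ of the kink solves a one-dimensional wave equation, so that neither
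$h$ nor its derivatives decay, whereas in \cite{Cu} it solves a
two-dimensional one. Conservation of energy bounds $h_t$ and $h_y$ in
$L^2(\R)$, but this allows $h$ to grow like $t^{1/2}$.

A similar difficulty occurs for line solitons $\varphi_{c_0}(x-2c_0t)$ of the
KP-II equation. Mizumachi \cite{Miz15} proved their stability modulo a local
amplitude $c(t,y)$ and a local phase $x(t,y)$, and later obtained the following.
\begin{theorem}\emph{(\cite{Miz19})}
\label{thm:KP}
If the initial perturbation $v_0$ of a KP-II line soliton has a sufficiently
small norm $\eps=\|\la x\ra(\la x\ra+\la y\ra)v_0\|_{H^1(\R^2)}$, then
$|x(t,y)-2c_0t|\le C\eps$ for all $t\ge0$ and $y\in\R$. For each $\kappa>0$, the
function $x(t,y)-2c_0t$ tends to a constant uniformly in
$|y|\le(\sqrt{8c_0}-\kappa)t$, and to $0$ uniformly in
$|y|\ge(\sqrt{8c_0}+\kappa)t$.
\end{theorem}
\begin{remark}
The idea of \cite{Miz19} is to estimate the phase itself, and not only its
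derivatives, by a substitute for d'Alembert's formula. The fundamental solution
of the modulation equation is bounded, so integrable data and integrable
forcing produce a plateau of bounded height. The remaining terms have to be
brought into divergence form or shown to have a similar structure.
For KP-II the modulation equation is a \emph{damped} wave equation, and the
damping is essential for the error terms. See \cite{Po,Miz26,Ya} for more recent
work on line solitary waves.
\end{remark}

We carry this idea over to \eqref{eq:NLW}, where there is no damping. Let
\begin{gather}
h_j(y)=-\frac1M\int_\R f_j(x,y)K'(x)\,dx\quad\text{for $j=0$, $1$,}\notag\\
\label{eq:hlin}
h_{lin}(t,y)=\frac{h_0(y-t)+h_0(y+t)}2+\frac12\int_{y-t}^{y+t}h_1(y')\,dy'\,.
\end{gather}
This is the phase shift predicted by the linearized equation. Our first result
says that the prediction is accurate for all time. It requires no spectral
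condition and no spatial weight.
\begin{theorem}
\label{thm:phase}
Assume \emph{(W)}. There are $\eps_0>0$ and $C>0$ with the following property.
If $\eps:=\|f_0\|_{H^1(\R^2)}+\|f_1\|_{L^2(\R^2)}<\eps_0$, then the solution of
\eqref{eq:NLW} and \eqref{eq:data} can be written as
\begin{equation}
\label{eq:decomp}
\phi(t,x,y)=K(x-h(t,y))+u(t,x,y)\,,
\end{equation}
where $h$ is continuous and, for every $t\ge0$,
\begin{gather}
\label{eq:orbital}
\|u(t)\|_{H^1(\R^2)}+\|u_t(t)\|_{L^2(\R^2)}+\|(h_t,h_y)(t)\|_{L^2(\R)}
+\sup_{y\in\R}\|u(t,\cdot,y)\|_{L^2(\R)}\le C\eps\,,\\
\label{eq:dAlembert}
\sup_{y\in\R}|h(t,y)-h_{lin}(t,y)|\le C\eps^2\,.
\end{gather}
\end{theorem}
The bound \eqref{eq:orbital} is the usual consequence of energy conservation.
The new point is \eqref{eq:dAlembert}. It shows that the unmodulated kink is
stable on each line $y=\mathrm{const}$, uniformly in $y$, although it is
unstable in $L^2(\R^2)$.
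\begin{corollary}
\label{cor:phase}
Let $\phi$ be as in Theorem~\ref{thm:phase}.
\begin{enumerate}
\item If $K'f_1\in L^1(\R^2)$, then
$$\sup_{t\ge0,\,y\in\R}\left(|h(t,y)|+\|\phi(t,\cdot,y)-K\|_{L^2(\R)}\right)
\le C\left(\eps+\|K'f_1\|_{L^1(\R^2)}\right)\,.$$
\item Let $g\in C_0^\infty(\R^2)$ with $\int_{\R^2}K'g\ne0$. If
$(f_0,f_1)=(0,\lambda g)$ and $\lambda\ne0$ is small, then
$\liminf_{t\to\infty}t^{-1/2}\|\phi(t)-K\|_{L^2(\R^2)}>0$.
\end{enumerate}
\end{corollary}

Our main result is the asymptotic stability of the sine-Gordon line kink.
\begin{theorem}
\label{thm:SG}
Let $W(\phi)=1-\cos\phi$, $K(x)=4\arctan e^x$ and $R\ge1$. There are $\eps_0>0$
and $C>0$ with the following property. Let $f_0,f_1\in C_0^\infty(\R^2)$ be
supported in $x^2+y^2\le R^2$, and let
$\eps:=\|f_0\|_{H^{25}}+\|f_1\|_{H^{24}}<\eps_0$. Then
\begin{equation}
\label{eq:decay}
|\phi(t,x,y)-K(x-h(t,y))|\le C\eps\la t\ra^{-5/8}\la t-|y|\ra^{-3/8}
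\end{equation}
for $t\ge0$ and $(x,y)\in\R^2$. Moreover, $|h|\le C\eps$, $h(t,y)=0$ for
$|y|\ge t+R$, and there is an $h_\infty\in\R$ such that
\begin{gather}
\label{eq:plateau}
|h(t,y)-h_\infty|\le C\eps\la t-|y|\ra^{-3/8}\quad\text{for $|y|\le t$,}\\
\label{eq:hinfty}
\left|h_\infty+\frac1{16}\int_{\R^2}K'(x)f_1(x,y)\,dxdy\right|\le C\eps^2\,.
\end{gather}
In particular, $\sup_{t\ge0}\|\phi(t)-K\|_{L^\infty(\R^2)}\le C\eps$, and for
every $\kappa>0$,
$$\lim_{t\to\infty}\sup_{x\in\R,\,|y|\le(1-\kappa)t}
|\phi(t,x,y)-K(x-h_\infty)|=0\,.$$
\end{theorem}
\begin{remark}
In each cone $|y|\le(1-\kappa)t$, the rate in \eqref{eq:decay} is $t^{-1}$, as
for free Klein--Gordon waves in the plane. No symmetry of the perturbation is
assumed, and the inverse scattering method is not used. The linearized operator
has a threshold resonance.
\end{remark}
\begin{remark}
Theorem~\ref{thm:phase} covers the $\phi^4$ model, but we do not prove decay of
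$u$ for that model. Its internal mode propagates along the kink as a
one-dimensional Klein--Gordon wave and decays too slowly for the argument of
Sections~\ref{sec:mod}--\ref{sec:decay}.
\end{remark}

Let us describe the proofs. Even if $u$ decays like $t^{-1}$, the forcing in the
wave equation for $h$ is only $O(t^{-2})$, which is not integrable over the light
cone. Conservation of the momentum in the $x$-direction, however, puts the whole
forcing into divergence form. The error in d'Alembert's formula then becomes an
integral over the two null planes $t'\pm y'=t\pm y$. Its integrand contains only
derivatives tangent to these planes, so the flux of the relative energy controls
it. This gives Theorem~\ref{thm:phase}.

For Theorem~\ref{thm:SG} we use the Bogomolny quantity
$v=\phi_x-2\sin(\phi/2)$, which solves a Klein--Gordon equation without
potential. This is a nonlinear form of the factorization of the linearized
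operator used in \cite{KMMV,LS}. As in \cite{Cu}, we treat the longitudinal and
the transverse variables differently. In $(t,y)$ we use the hyperbolic
coordinates of \cite{Kl,De,LSo}, and in $x$ we use the one-dimensional dispersive
estimate. Once $u$ is known to decay, the formula on the null planes yields
\eqref{eq:plateau}.

We end this section with some notation. We write $(f,g)=\int_\R fg\,dx$ and
$\|f\|_p=\|f\|_{L^p(\R_x)}$, with the other variables regarded as parameters.
We put $\la a\ra=\sqrt{1+a^2}$ and $K_a(x)=K(x-a)$. The notation $A\lesssim B$
means $A\le CB$ with $C$ depending only on $W$ and $R$.
\bigskip

\section{Preliminaries}
\label{sec:pre}
\subsection{The relative energy and the Cauchy problem}
For $\varphi\in K+H^1(\R)$, let
$$\fe(\varphi)=\int_\R\left\{\tfrac12\varphi_x^2+W(\varphi)\right\}dx-M\,.$$
Since $K''=W'(K)$ and $W(K)=\frac12(K')^2$, we have for every $a\in\R$
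\begin{equation}
\label{eq:e}
\fe(K_a+u)=\int_\R\left\{\tfrac12u_x^2+W(K_a+u)-W(K_a)-W'(K_a)u\right\}dx\,.
\end{equation}
Taylor's formula for $|u|\le1$ and the inequality $W\ge0$ for $|u|\ge1$ give
\begin{equation}
\label{eq:Taylor}
W(K_a+u)-W(K_a)-W'(K_a)u-\tfrac12W''(K_a)u^2\ge-C\min\{u^2,|u|^3\}\,.
\end{equation}

\begin{lemma}
\label{lem:coercive}
There is a $\delta_0>0$ with the following property. If $\varphi\in K+L^2(\R)$ and
$d(\varphi):=\inf_{a\in\R}\|\varphi-K_a\|_2<\delta_0$, then the infimum is attained
at a unique point $h$, which depends smoothly on $\varphi$. The function
$u=\varphi-K_h$ satisfies $(u,K_h')=0$, and
\begin{equation}
\label{eq:coercive}
\|u\|_{H^1(\R)}^2\lesssim\fe(\varphi)\quad\text{if $u\in H^1(\R)$.}
\end{equation}
If $\varphi=K+f$ and $\|f\|_2<\delta_0$, then $h=-M^{-1}(f,K')+O(\|f\|_2^2)$.
\end{lemma}
\begin{proof}
The distance $\|K_a-K_b\|_2$ is at least a constant times $\min\{1,|a-b|\}$, and it
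tends to infinity with $|a-b|$. Hence minimizers exist and lie within $O(\delta_0)$
of each other. Near a minimizer,
$$\pd_a^2\|\varphi-K_a\|_2^2=2M-2(\varphi-K_a,K_a'')>0\,.$$
This gives uniqueness. Smoothness and the expansion of $h$ follow by applying the
implicit function theorem to $(\varphi-K_h,K_h')=0$.

The operator $-\pd_x^2+W''(K_h)$ annihilates the positive function $K_h'$, and its
essential spectrum begins at $\min_\pm W''(a_\pm)>0$. So its quadratic form is
coercive in $H^1(\R)$ on the orthogonal complement of $K_h'$. Since
$\|u\|_3^3\lesssim\|u\|_2\|u\|_{H^1(\R)}^2$, the bound \eqref{eq:coercive} follows
from \eqref{eq:e} and \eqref{eq:Taylor}.
\end{proof}

By (W) and the Sobolev inequality, $f\mapsto W'(K+f)-W'(K)$ is Lipschitz from
bounded subsets of $H^1(\R^2)$ to $L^2(\R^2)$. The standard theory of semilinear
wave equations therefore gives local well-posedness of \eqref{eq:NLW} for
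$(\phi-K,\phi_t)\in H^1\times L^2$, with persistence of regularity and finite speed
of propagation. The relative energy
$$E=\int_\R e(t,y)\,dy\,,\quad
e=\tfrac12\|\phi_t\|_2^2+\tfrac12\|\phi_y\|_2^2+\fe(\phi)\,,$$
is conserved, and $E\lesssim\eps^2$ for data of small norm $\eps$. By \eqref{eq:e}
and \eqref{eq:Taylor}, the quantity $E+C\|\phi-K\|_{L^2(\R^2)}^2$ controls the square
of the $H^1\times L^2$ norm if $C$ is large. Gronwall's inequality then shows that
solutions are global.

If $f_0,f_1\in C_0^\infty(\R^2)$, we multiply \eqref{eq:NLW} by $\phi_t$ and by
$\phi_x$ and integrate in $x$. This gives the local conservation laws
\begin{equation}
\label{eq:laws}
\pd_te=\pd_y(\phi_t,\phi_y)\,,\qquad \pd_t(\phi_t,\phi_x)=\pd_y(\phi_y,\phi_x)\,.
\end{equation}

\subsection{Decay estimates for the linear Klein--Gordon equation}
We will use the following standard estimate in one space dimension.
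\begin{lemma}
\label{lem:KG}
Let $w(s,x)$ be smooth and compactly supported in $x$, and suppose that
$w_{ss}-w_{xx}+w=F$ for $s\ge s_1$. Then
\begin{multline*}
\|w(s)\|_\infty+\|w_x(s)\|_\infty+\|w_s(s)\|_\infty\\
\lesssim\la s-s_1\ra^{-1/2}\left(\|w(s_1)\|_{W^{4,1}}+\|w_s(s_1)\|_{W^{2,1}}\right)
+\int_{s_1}^s\la s-s'\ra^{-1/2}\|F(s')\|_{W^{2,1}}\,ds'\,.
\end{multline*}
\end{lemma}
\begin{proof}
By Duhamel's formula, it is enough to know that the kernel of $m(D)e^{is\la D\ra}$ is
$O(\la s\ra^{-1/2})$ when $m$ is a symbol of order $-2$. On a dyadic region
$\la\xi\ra\simeq\lambda$, the second derivative of $\la\xi\ra$ is comparable to
$\lambda^{-3}$. By van der Corput's lemma, this region contributes
$O(\lambda^{-2}\min\{\lambda,\lambda^{3/2}|s|^{-1/2}\})$, which can be summed.
\end{proof}
\bigskip

\section{Decomposition of solutions around line kinks}
\label{sec:decomp}
In this section $f_0,f_1\in C_0^\infty(\R^2)$, and $\eps$ is as in
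Theorem~\ref{thm:phase}. Whenever $d(\phi(t,\cdot,y))<\delta_0$, we define $h(t,y)$
and $u(t,\cdot,y)$ by Lemma~\ref{lem:coercive}. Thus \eqref{eq:decomp} holds and
\begin{equation}
\label{eq:orth}
(u,K_h')=0\,.
\end{equation}
Let $p=(u,K_h'')$, and let $\pd$ be any directional derivative in $(t,y)$.
Differentiating \eqref{eq:decomp} and \eqref{eq:orth}, we obtain
\begin{equation}
\label{eq:dphi}
\pd\phi=-(\pd h)K_h'+\pd u\,,\quad (\pd u,K_h')=p\,\pd h\,,\quad
(\pd\phi,K_h')=-(M-p)\,\pd h\,.
\end{equation}
We may take $\delta_0$ so small that $|p|\le M/2$. Then
\begin{equation}
\label{eq:dh}
|\pd h|+\|\pd u\|_2\lesssim\|\pd\phi\|_2\,.
\end{equation}

\begin{proposition}
\label{prop:orbital}
If $\eps$ is small enough, then $h$ and $u$ are defined and smooth for all $t\ge0$
and $y\in\R$, and \eqref{eq:orbital} holds.
\end{proposition}
\begin{proof}
Since $H^1(\R^2)$ embeds into the space of bounded continuous maps
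$\R_y\to L^2(\R_x)$, the function $m(t)=\sup_yd(\phi(t,\cdot,y))$ is continuous, and
$m(0)\lesssim\eps$. As long as $m(t)<\delta_0$, it follows from \eqref{eq:coercive}
and \eqref{eq:dh} that
$$\int_\R\left(\|u\|_{H^1(\R)}^2+\|u_t\|_2^2+\|u_y\|_2^2+h_t^2+h_y^2\right)dy
\lesssim E\lesssim\eps^2\,.$$
Consequently
$m(t)^2=\sup_y\|u\|_2^2\le2\int_\R\|u\|_2\|u_y\|_2\,dy\lesssim\eps^2$. For small
$\eps$, the function $m(t)$ can never reach $\delta_0$.
\end{proof}
\bigskip

\section{D'Alembert's formula for the phase shift}
\label{sec:dAlembert}
Here we prove Theorem~\ref{thm:phase} and Corollary~\ref{cor:phase}. For a point
$(t,y)$ with $t>0$, consider the null segments
$$\gamma_\pm=\{(t',y\pm(t-t'))\mid0\le t'\le t\}\,,$$
oriented towards $(t,y)$, and their tangent vectors $L_\pm=\pd_t\mp\pd_y$. Let
$r=r_t\,dt+r_y\,dy$ be the $1$-form whose value on a tangent vector $\pd$ is
\begin{equation}
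\label{eq:r}
r(\pd)=2p\,\pd h+(\pd u,u_x)\,.
\end{equation}

\begin{lemma}
\label{lem:flux}
Let $\phi$ be as in Proposition~\ref{prop:orbital}. Then
\begin{equation}
\label{eq:formula}
2Mh(t,y)=M\{h(0,y-t)+h(0,y+t)\}-\int_{y-t}^{y+t}(\phi_t,\phi_x)(0,y')\,dy'
+\sum_\pm\int_{\gamma_\pm}r\,,
\end{equation}
and
\begin{equation}
\label{eq:flux}
\sum_\pm\int_{\gamma_\pm}|r(L_\pm)|\,dt'\lesssim E\,.
\end{equation}
\end{lemma}
\begin{proof}
Integrate the two identities \eqref{eq:laws} over the triangle bounded by
$\gamma_+$, $\gamma_-$ and the line $t'=0$. The result is
\begin{align}
\label{eq:flux1}
\sum_\pm\int_{\gamma_\pm}\left\{\tfrac12\|L_\pm\phi\|_2^2+\fe(\phi)\right\}dt'
&=\int_{y-t}^{y+t}e(0,y')\,dy'\le E\,,\\
\label{eq:flux2}
\sum_\pm\int_{\gamma_\pm}(L_\pm\phi,\phi_x)\,dt'
&=\int_{y-t}^{y+t}(\phi_t,\phi_x)(0,y')\,dy'\,.
\end{align}
The inequality in \eqref{eq:flux1} holds because $e\ge0$ by \eqref{eq:coercive}.

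We have $\phi_x=K_h'+u_x$ and $(K_h',u_x)=-p$. Together with \eqref{eq:dphi}, this
gives
$$(\pd\phi,\phi_x)=-M\,\pd h+2p\,\pd h+(\pd u,u_x)=-M\,\pd h+r(\pd)\,.$$
Inserting this identity into \eqref{eq:flux2} proves \eqref{eq:formula}.

Since $|p|\lesssim\|u\|_2$, it follows from \eqref{eq:dh} and \eqref{eq:coercive}
that
$$|r(L_\pm)|\lesssim\|L_\pm\phi\|_2\|u\|_{H^1(\R)}
\lesssim\|L_\pm\phi\|_2^2+\fe(\phi)\,.$$
Now \eqref{eq:flux} follows from \eqref{eq:flux1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
Suppose first that $f_0,f_1\in C_0^\infty(\R^2)$. Since
$\sup_y\|f_0(\cdot,y)\|_2\lesssim\eps$, Lemma~\ref{lem:coercive} gives
$h(0,y)=h_0(y)+O(\eps^2)$ uniformly in $y$. Also,
$$(\phi_t,\phi_x)(0,y)=-Mh_1(y)+(f_1,\pd_xf_0)\,,\quad
\int_\R|(f_1,\pd_xf_0)|\,dy\le\eps^2\,.$$
Hence \eqref{eq:dAlembert} follows from Lemma~\ref{lem:flux}, while
\eqref{eq:orbital} is Proposition~\ref{prop:orbital}.

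For general data, take approximations in $C_0^\infty(\R^2)$ which converge in
$H^1\times L^2$. The corresponding solutions converge in $C([0,T];H^1\times L^2)$ for
every $T$, and therefore in $L^2(\R_x)$ uniformly for $(t,y)\in[0,T]\times\R$. So the
functions $h$ and $h_{lin}$ converge uniformly on that set, and
\eqref{eq:dAlembert} passes to the limit. So does \eqref{eq:orbital}, by weak lower
semicontinuity of the norms.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:phase}]
The first part follows from \eqref{eq:hlin}, \eqref{eq:orbital},
\eqref{eq:dAlembert} and the inequality $\|K_h-K\|_2\le\sqrt M|h|$. For the second
part, let $g$ be supported in $|y|\le R$. If $|y|\le t-R$, then
$$h(t,y)=-\frac{\lambda}{2M}\int_{\R^2}K'g+O(\lambda^2)\,.$$
For small $\lambda$, this gives $\|K_h-K\|_2\ge c|\lambda|$ in that region, with $c>0$
depending on $g$. By \eqref{eq:orbital},
$\|\phi(t)-K\|_{L^2(\R^2)}\ge c|\lambda|\sqrt{t-R}-O(|\lambda|)$ for $t\ge R$.
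\end{proof}
\bigskip

\section{Modulation equations for the sine-Gordon equation}
\label{sec:mod}
From now on, $\phi$ and $\eps$ are as in Theorem~\ref{thm:SG}. Then $M=8$, and
Proposition~\ref{prop:orbital} applies. We write
$$\sigma=\sech(x-h)=\sin\frac{K_h}2=\frac12K_h'\,,\quad
\tau=\tanh(x-h)=-\cos\frac{K_h}2\,,$$
and
$$\Box=\pd_t^2-\pd_y^2\,,\quad Q(f,g)=f_tg_t-f_yg_y\,.$$
The letter $c$ will denote various smooth functions of $(K_h,u)$. Note that $\sigma$
and $\tau$ are such functions.

Let
$$v=\phi_x-2\sin\frac\phi2\,,\quad A=\pd_x+\tau\,.$$
Substituting \eqref{eq:decomp}, we find
$v=u_x+2\sigma(1-\cos\frac u2)+2\tau\sin\frac u2$. In other words,
\begin{equation}
\label{eq:Au}
Au=v+c(K_h,u)u^2\,,\quad (u,\sigma)=0\,.
\end{equation}

\begin{lemma}
\label{lem:eqs}
The functions $v$ and $h$ satisfy
\begin{align}
\label{eq:v}
\Box v-v_{xx}+v&=\cN:=\frac12\sin\frac\phi2\,\{Q(\phi,\phi)-v^2\}\,,\\
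\label{eq:h}
\Box h&=\cG:=\frac{(n,K_h')+2(Q(h,u),K_h'')-(u,K_h''')Q(h,h)}{8-p}\,,
\end{align}
where $n=\sin(K_h+u)-\sin K_h-u\cos K_h$.
\end{lemma}
\begin{proof}
Put $\Sigma=\sin(\phi/2)$. Then $\cos\phi=1-2\Sigma^2$ and
$\cos(\phi/2)\sin\phi=2\Sigma(1-\Sigma^2)$. By \eqref{eq:NLW},
$$(\Box-\pd_x^2)v=-(1-2\Sigma^2)\phi_x+2\Sigma(1-\Sigma^2)
+\frac\Sigma2\{Q(\phi,\phi)-\phi_x^2\}\,.$$
Substituting $\phi_x=v+2\Sigma$ gives \eqref{eq:v}.

Next, take the Lorentzian divergence of the last identity in \eqref{eq:dphi}:
$$(\Box\phi,K_h')-(Q(h,\phi),K_h'')=-(8-p)\Box h+Q(h,p)\,.$$
Because $(-\pd_x^2+\cos K_h)K_h'=0$, we have $(\Box\phi,K_h')=-(n,K_h')$. Also,
$$(Q(h,\phi),K_h'')=(Q(h,u),K_h'')\,,\quad
Q(h,p)=(Q(h,u),K_h'')-(u,K_h''')Q(h,h)\,.$$
These identities give \eqref{eq:h}.
\end{proof}

We translate time so that the data are given at $t=s_0:=R+1$. By finite speed of
propagation, $\phi=K$ for $x^2+y^2\ge(t-1)^2$ and $t\ge s_0$. In the region $t>|y|$ we
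use the coordinates
$$t=s\cosh\theta\,,\quad y=s\sinh\theta\,,\quad \rho=\log s\,.$$
In these coordinates,
$$\Box=\pd_s^2+s^{-1}\pd_s-s^{-2}\pd_\theta^2=s^{-2}(\pd_\rho^2-\pd_\theta^2)\,,\quad
Q(f,g)=f_sg_s-s^{-2}f_\theta g_\theta\,.$$
For $s\ge s_0$, we have
\begin{equation}
\label{eq:supp}
h=u=v=0\quad\text{if $|\theta|\ge\log s$,}\qquad v=0\quad\text{if $|x|\ge s$.}
\end{equation}

Let
$$\bu=(u,u_x,u_s,s^{-1}u_\theta)\,,\quad \bv=(v,v_x,v_s,s^{-1}v_\theta)\,,\quad
\bh=(h_s,s^{-1}h_\theta)\,.$$
For a multi-index $\alpha$, let $\Gamma^\alpha=\pd_x^{\alpha_1}\pd_\theta^{\alpha_2}$.
We use the following norms, all of which are functions of $(s,\theta)$:
\begin{gather*}
|F|_{k,q}=\sum_{|\alpha|\le k}\|\Gamma^\alpha F\|_q\,,\quad
H_k=\sum_{j\le k}|\pd_\theta^j\bh|\,,\\
E_k=|\bv|_{k,2}+H_k\,,\quad D_k=|\bv|_{k,\infty}+H_k\,.
\end{gather*}
With $\delta=1/100$ and $S\ge s_0$, let
$$\bM_1(S)=\sup_{s_0\le s\le S}s\,\|D_{10}(s,\cdot)\|_{L^\infty(\R)}\,,\quad
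\bM_2(S)=\sup_{s_0\le s\le S}s^{1/2-\delta}\|E_{20}(s,\cdot)\|_{L^2(\R)}\,.$$

The part of the cone $|y|\le t-1$, $t\ge s_0$, in which $s\le s_0$ is contained in
$t\le s_0^2$. There the local theory in $H^{25}\times H^{24}$ shows that all derivatives
of $\phi-K$ of order at most $23$ are $O(\eps)$. By Lemma~\ref{lem:coercive}, the same
is true of $h$, and
\begin{equation}
\label{eq:init}
D_{20}(s_0,\theta)+E_{20}(s_0,\theta)\lesssim\eps\,,\quad
\bM_1(s_0)+\bM_2(s_0)\lesssim\eps\,.
\end{equation}

We need the following estimates, which are proved in Appendix~\ref{ap:claim}.
\begin{claim}
\label{cl:nonl}
There is a $\mu_0>0$ with the following property. Suppose that $\eps\le\mu\le\mu_0$ and
$D_{10}(s,\theta)\le\mu/s$ at a point with $s\ge s_0$. Then, at that point and for
$0\le k\le20$,
\begin{gather}
\label{eq:u-est}
|\bu|_{10,\infty}\lesssim|\bv|_{10,\infty}\,,\quad |\bu|_{k,2}\lesssim E_k\,,\quad
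|\bu|_{k,\infty}\lesssim D_k\,,\\
\label{eq:N2}
|\cN|_{k,2}+\sum_{j\le k}|\pd_\theta^j\cG|\lesssim\mu s^{-1}E_k\,,\\
\label{eq:N1}
|\cN|_{k,1}\lesssim(\mu s^{-1}+E_k^2)D_k\,,\\
\label{eq:G}
\sum_{j\le10}|\pd_\theta^j\cG|\lesssim\mu s^{-1}|\bv|_{10,\infty}\,.
\end{gather}
\end{claim}
\bigskip

\section{The energy estimate on hyperboloids}
\label{sec:energy}
In this section we bound $\bM_2(S)$, assuming that $\bM_1(S)$ is small. The operators
$\Gamma^\alpha$ commute with $\Box$. By \eqref{eq:v}, the functions
$w_\alpha=s^{1/2}\Gamma^\alpha v$ satisfy
\begin{equation}
\label{eq:w}
\left(\pd_s^2-s^{-2}\pd_\theta^2-\pd_x^2+1+\frac1{4s^2}\right)w_\alpha
=s^{1/2}\Gamma^\alpha\cN\,.
\end{equation}

\begin{lemma}
\label{lem:energy}
If $\mu_0$ is small enough, $\eps\le\mu\le\mu_0$ and $\bM_1(S)\le\mu$, then
$\bM_2(S)\lesssim\eps$.
\end{lemma}
\begin{proof}
Let
\begin{align*}
\cE(s)={}&\sum_{|\alpha|\le20}\int_{\R^2}\left\{(\pd_sw_\alpha)^2
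+s^{-2}(\pd_\theta w_\alpha)^2+(\pd_xw_\alpha)^2
+\left(1+\frac1{4s^2}\right)w_\alpha^2\right\}dxd\theta\\
&+\sum_{j\le20}s\int_\R|\pd_\theta^j\bh|^2\,d\theta\,.
\end{align*}
Then $\cE(s)$ is comparable to $s\|E_{20}(s,\cdot)\|_{L^2}^2$. The coefficients in the
first sum are nonincreasing in $s$. By \eqref{eq:w}, the derivative of that sum is at most
$$2s^{1/2}\sum_{|\alpha|\le20}\int_{\R^2}\pd_sw_\alpha\,\Gamma^\alpha\cN\,dxd\theta\,.$$
For $g=\pd_\theta^jh$, we have by \eqref{eq:h}
$$\frac d{ds}\int_\R s(g_s^2+s^{-2}g_\theta^2)\,d\theta
=-\int_\R(g_s^2+s^{-2}g_\theta^2)\,d\theta+2s\int_\R g_s\,\pd_\theta^j\cG\,d\theta\,.$$
Thus \eqref{eq:N2} yields $\cE'(s)\le C\mu s^{-1}\cE(s)$. If $C\mu_0\le2\delta$, then
\eqref{eq:init} gives $\cE(s)\lesssim\eps^2s^{2\delta}$ for $s\in[s_0,S]$.
\end{proof}

Under the assumptions of Lemma~\ref{lem:energy}, the Sobolev inequality in $\theta$ and
in $x$ gives
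\begin{equation}
\label{eq:Sob}
E_{19}(s,\theta)+D_{18}(s,\theta)\lesssim\eps s^{-1/2+\delta}\,.
\end{equation}
We interpolate between the uniform norms of $\bv(s)$ and $\bh(s)$ of orders $10$ and
$18$, and obtain
\begin{equation}
\label{eq:interp}
D_{12}(s,\theta)\lesssim(\mu s^{-1})^{3/4}(\eps s^{-1/2+\delta})^{1/4}
\le\mu s^{-7/8+\delta/4}\,.
\end{equation}
\bigskip

\section{Decay estimates for the radiation and the modulation parameter}
\label{sec:decay}
We now bound $\bM_1(S)$. For each fixed $\theta$, we regard \eqref{eq:w} as a
Klein--Gordon equation in $(s,x)$:
\begin{equation}
\label{eq:w1D}
(\pd_s^2-\pd_x^2+1)w_\alpha=\cF_\alpha:=s^{1/2}\Gamma^\alpha\cN
+s^{-2}\left(\pd_\theta^2w_\alpha-\tfrac14w_\alpha\right)\,.
\end{equation}

\begin{lemma}
\label{lem:v-decay}
Under the assumptions of Lemma~\ref{lem:energy}, we have for $s\in[s_0,S]$,
$\theta\in\R$ and $|\alpha|\le10$
\begin{gather}
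\label{eq:F}
\|\cF_\alpha\|_{W^{2,1}(\R_x)}\lesssim(\eps+\mu^2)s^{-5/4}\,,\\
\label{eq:v-decay}
|\bv|_{10,\infty}\lesssim(\eps+\mu^2)s^{-1}e^{-|\theta|/4}\,.
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{eq:N1}, \eqref{eq:Sob} and \eqref{eq:interp},
$$|\cN|_{12,1}\lesssim\mu s^{-1+2\delta}\cdot\mu s^{-7/8+\delta/4}\le\mu^2s^{-7/4}\,.$$
The function $v$ is supported in $|x|\le s$. So the Cauchy--Schwarz inequality and
\eqref{eq:Sob} give
$$s^{-2}\left\|\pd_\theta^2w_\alpha-\tfrac14w_\alpha\right\|_{W^{2,1}}
\lesssim s^{-1}E_{14}\lesssim\eps s^{-3/2+\delta}\,.$$
This proves \eqref{eq:F}.

By \eqref{eq:supp}, it is enough to prove \eqref{eq:v-decay} for
$s\ge s_\theta:=\max\{s_0,e^{|\theta|}\}$. If $e^{|\theta|}\ge s_0$, then $w_\alpha$ and
$\pd_sw_\alpha$ vanish at $s=s_\theta$. Otherwise $\theta$ lies in a fixed bounded
interval, and their norms in $W^{4,1}\times W^{2,1}$ are $O(\eps)$ by \eqref{eq:init}.
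We apply Lemma~\ref{lem:KG} with $s_1=s_\theta$, and use
$$\int_{s_\theta}^s\la s-s'\ra^{-1/2}(s')^{-5/4}\,ds'\lesssim s^{-1/2}s_\theta^{-1/4}\,.$$
It follows that
$$\|w_\alpha\|_\infty+\|\pd_xw_\alpha\|_\infty+\|\pd_sw_\alpha\|_\infty
\lesssim(\eps+\mu^2)s^{-1/2}e^{-|\theta|/4}\,.$$
This gives \eqref{eq:v-decay} for the components $v$, $v_x$ and $v_s$. For the last
component, \eqref{eq:Sob} and $e^{|\theta|}\le s$ give
$$|s^{-1}v_\theta|_{10,\infty}\le s^{-1}D_{11}\lesssim\eps s^{-3/2+\delta}
\le\eps s^{-1}e^{-|\theta|/4}\,.\qedhere$$
\end{proof}

The factor $e^{-|\theta|/4}$ is integrable along the characteristics of \eqref{eq:h}.
This is what makes the next estimate possible without a logarithmic loss.
\begin{lemma}
\label{lem:h-decay}
Under the assumptions of Lemma~\ref{lem:energy}, we have $\bM_1(S)\lesssim\eps+\mu^2$.
\end{lemma}
\begin{proof}
Let $j\le10$. By \eqref{eq:h}, \eqref{eq:G} and \eqref{eq:v-decay},
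$$\left|(\pd_\rho\mp\pd_\theta)(\pd_\rho\pm\pd_\theta)\pd_\theta^jh\right|
=s^2|\pd_\theta^j\cG|\lesssim\mu(\eps+\mu^2)e^{-|\theta|/4}\,.$$
We integrate along the lines $\theta\pm\rho=\mathrm{const}$, starting from
$\rho=\log s_0$, and use \eqref{eq:init}. The result is
$|(\pd_\rho\pm\pd_\theta)\pd_\theta^jh|\lesssim\eps+\mu^2$. Since
$\bh=s^{-1}(h_\rho,h_\theta)$, we obtain $sH_{10}\lesssim\eps+\mu^2$. Together with
\eqref{eq:v-decay}, this proves the lemma.
\end{proof}

\begin{proposition}
\label{prop:global}
If $\eps$ is small enough, then $\bM_1(\infty)+\bM_2(\infty)\lesssim\eps$. Moreover, for
$s\ge s_0$ and $\theta\in\R$,
\begin{gather}
\label{eq:final1}
|\bu|_{10,\infty}+|\bv|_{10,\infty}\lesssim\eps s^{-1}e^{-|\theta|/4}\,,\quad
|h_\rho|+|h_\theta|\lesssim\eps\,,\\
\label{eq:final2}
|\bu|_{1,2}+|\bv|_{1,2}\lesssim\eps s^{-1/2+\delta}\,,\quad
\|\cF_0\|_1\lesssim\eps s^{-5/4}\,.
\end{gather}
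\end{proposition}
\begin{proof}
Take $\mu=B\eps$, where $B$ is a large constant. By \eqref{eq:init}, we have
$\bM_1(s_0)\le\mu/2$. If $\bM_1(S)\le\mu$, then Lemma~\ref{lem:h-decay} gives
$\bM_1(S)\le C(\eps+B^2\eps^2)$. This is at most $\mu/2$ when $B\ge4C$ and
$B^2\eps\le1$. Since $\bM_1$ is continuous, $\bM_1(S)\le\mu$ for every $S$. The remaining
bounds follow from Lemmas~\ref{lem:energy} and \ref{lem:v-decay}, \eqref{eq:u-est} and
\eqref{eq:Sob}.
\end{proof}
\bigskip

\section{Convergence of the phase shift}
\label{sec:limit}
The bound $|h|\lesssim\eps$ is already contained in Corollary~\ref{cor:phase}. To prove
that $h$ converges, we return to \eqref{eq:formula} and determine the asymptotics of the
form $r=r_\rho\,d\rho+r_\theta\,d\theta$.

\begin{lemma}
\label{lem:momentum}
There is a continuous function $I_\infty$ with
$|I_\infty(\theta)|\lesssim\eps^2e^{-3|\theta|/4}$ such that
$$|r_\rho-I_\infty(\theta)|+|r_\theta|\lesssim\eps^2s^{-3/4}
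\quad\text{for $s\ge s_\theta$.}$$
\end{lemma}
\begin{proof}
By \eqref{eq:r} and Proposition~\ref{prop:global}, we have $|p|\lesssim\eps/s$ and
\begin{equation}
\label{eq:r-est}
|r_\theta|+|r_\rho-s(u_s,u_x)|\lesssim\eps^2s^{-1+2\delta}\,.
\end{equation}

Let $J=\pd_x(1-\pd_x^2)^{-1}$. This operator is skew-adjoint, and its kernel is
$-\frac12\sgn(x-x')e^{-|x-x'|}$. With $w_0=s^{1/2}v$, put
$$I(s,\theta)=(\pd_sw_0,Jw_0)=s(v_s,Jv)\,.$$
Since $((1-\pd_x^2)w_0,Jw_0)=0$, it follows from \eqref{eq:w1D} that
$$|\pd_sI|=|(\cF_0,Jw_0)|\le\|\cF_0\|_1\|w_0\|_\infty\lesssim\eps^2s^{-7/4}\,.$$
Thus $I(s,\theta)$ has a limit $I_\infty(\theta)$ as $s\to\infty$, and
\begin{equation}
\label{eq:I}
|I(s,\theta)-I_\infty(\theta)|\lesssim\eps^2s^{-3/4}\,.
\end{equation}
If $e^{|\theta|}\ge s_0$, then $I(s_\theta,\theta)=0$. Otherwise
$I(s_\theta,\theta)=O(\eps^2)$. So \eqref{eq:I} at $s=s_\theta$ gives the bound on
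$I_\infty$.

It remains to compare $I$ with $s(u_s,u_x)$. By \eqref{eq:Au}, its derivative in $s$, and
Proposition~\ref{prop:global},
$$\|v-Au\|_2+\|v_s-Au_s\|_2\lesssim\eps^2s^{-3/2+\delta}\,.$$
Hence $(v_s,Jv)=(u_s,A^*JAu)+O(\eps^3s^{-2+2\delta})$. Using
$J\pd_x=(1-\pd_x^2)^{-1}-1$, we compute
$$A^*JA=\pd_x+T\,,\quad T=(\tau J\tau-J)+[\tau,(1-\pd_x^2)^{-1}]\,.$$
The addition formulas for hyperbolic functions give
$$1-\tau(x)\tau(x')=\sigma(x)\sigma(x')\cosh(x-x')\,,\quad
\tau(x)-\tau(x')=\sigma(x)\sigma(x')\sinh(x-x')\,.$$
So the kernel of $T$ is bounded by $\frac12\sigma(x)\sigma(x')$, and
$$|(u_s,Tu)|\lesssim\|u_s\|_\infty\|u\|_\infty\lesssim\eps^2s^{-2}\,.$$
Therefore $|I-s(u_s,u_x)|\lesssim\eps^2s^{-1+2\delta}$. Combined with \eqref{eq:r-est}
and \eqref{eq:I}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SG}]
We keep the translated time variable. Since
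$$s^{-1}e^{-|\theta|/4}=(t+|y|)^{-5/8}(t-|y|)^{-3/8}\,,$$
and $u$ vanishes for $t-|y|\le1$, the estimate \eqref{eq:decay} follows from
\eqref{eq:final1} when $s\ge s_0$, and from the local theory otherwise. The bound
$|h|\lesssim\eps$ follows from Corollary~\ref{cor:phase}, and the vanishing of $h$ outside
the cone from finite speed of propagation.

Define $h_\infty$ by
$$16h_\infty=-\int_{\R^2}f_1(K'+\pd_xf_0)\,dxdy+\int_\R I_\infty(\theta)\,d\theta\,.$$
Lemma~\ref{lem:momentum} gives \eqref{eq:hinfty}. In particular $|h_\infty|\lesssim\eps$,
so it is enough to prove \eqref{eq:plateau} for $t-|y|\ge s_0^2$.

For such a point, apply \eqref{eq:formula} with initial time $s_0$. The base of the
triangle contains $[-R,R]$, and $h$ vanishes at its endpoints. Consequently
\begin{equation}
\label{eq:formula2}
16(h(t,y)-h_\infty)=\sum_\pm\int_{\gamma_\pm}r-\int_\R I_\infty(\theta')\,d\theta'\,.
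\end{equation}
Let $\beta_\pm=\log(t\pm y)=\rho\pm\theta$. On $\gamma_\pm$, the form $r$ vanishes until
$t'\mp y'=1$. The rest of $\gamma_\pm$ is given by
$$\theta'=\pm(\beta_\pm-\rho')\,,\quad \beta_\pm/2\le\rho'\le\rho\,,$$
and it lies in the region $s'\ge s_{\theta'}$. By Lemma~\ref{lem:momentum},
\begin{align*}
\int_{\gamma_+}r&=\int_\theta^{\beta_+/2}I_\infty(\theta')\,d\theta'
+O\bigl(\eps^2e^{-3\beta_+/8}\bigr)\,,\\
\int_{\gamma_-}r&=\int_{-\beta_-/2}^\theta I_\infty(\theta')\,d\theta'
+O\bigl(\eps^2e^{-3\beta_-/8}\bigr)\,.
\end{align*}
We insert these expressions into \eqref{eq:formula2} and use the decay of $I_\infty$. This
gives
$$|h(t,y)-h_\infty|\lesssim\eps^2(t-|y|)^{-3/8}\,,$$
which proves \eqref{eq:plateau}. The last two assertions of the theorem follow from
\eqref{eq:decay}, \eqref{eq:plateau} and the bound on $h$.
\end{proof}
\bigskip

\appendix
\section{Estimates of the nonlinear terms}
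\label{ap:claim}
This appendix contains the proof of Claim~\ref{cl:nonl}. All estimates are at a fixed point
$(s,\theta)$, and $q$ stands for $2$ or $\infty$. We begin with three observations.

First, $u$ is uniformly small. Indeed, $|u_x|\le|v|+4\le5$, and $\|u\|_2\lesssim\eps$ by
Proposition~\ref{prop:orbital}. Hence
\begin{equation}
\label{eq:usmall}
\|u\|_\infty^3\lesssim\|u\|_2^2\|u_x\|_\infty\lesssim\eps^2\,.
\end{equation}

Second, we can invert $A$. For a function $F$ of $x$,
$$F(x)=F(h)\sigma(x)+\int_h^x\frac{\sigma(x)}{\sigma(x')}(AF)(x')\,dx'\,,$$
and $\sigma(x)/\sigma(x')\le2e^{-|x-x'|}$ when $x'$ lies between $h$ and $x$. The integral is
bounded in $L^q$ by Young's inequality, and $F(h)$ is found by pairing with $\sigma$. Thus
\begin{equation}
\label{eq:inverse}
\|F\|_q\lesssim\|AF\|_q+|(F,\sigma)|\,.
\end{equation}

Third, we record the form of the Leibniz rule that we need. We have $\pd_xK_h=2\sigma$ and
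$\pd_\theta K_h=-2\sigma h_\theta$. Therefore $\Gamma^\alpha\{c(K_h,u)F_1\cdots F_l\}$ is a
sum of terms
\begin{equation}
\label{eq:Leibniz}
\tilde c(K_h,u)\prod_a\pd_\theta^{j_a}h\,\prod_b\Gamma^{\beta_b}u\,
\prod_{i=1}^l\Gamma^{\alpha_i}F_i\,,
\end{equation}
where $j_a\ge1$, $|\beta_b|\ge1$, and the sum of all the orders is at most $|\alpha|$. The
coefficient $\tilde c$ is bounded. It contains a factor $\sigma$ if $c$ does, and also if
some factor $\pd_\theta^{j_a}h$ is present.

Call a factor in \eqref{eq:Leibniz} \emph{high} if its order exceeds $10$, and \emph{low}
otherwise. If $|\alpha|\le k\le20$, there is at most one high factor. For $1\le j\le k$,
\begin{equation}
\label{eq:hj}
|\pd_\theta^jh|\le sH_{j-1}\le
\begin{cases}
\mu&\text{if $j\le10$,}\\
sH_k&\text{if $j>10$.}
\end{cases}
\end{equation}
A high derivative of $h$ thus costs a factor $s$. It always comes with the weight $\sigma$,
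and the loss will be compensated by a low factor of size $\mu/s$.

\begin{proof}[Proof of \eqref{eq:u-est}]
We first estimate $\Gamma^\alpha u$ for $|\alpha|=k$, by induction on $k$. If $\alpha_1\ge1$,
we differentiate the identity $u_x=v-\tau u+cu^2$. If $\alpha_1=0$, we apply $\pd_\theta^k$
to both identities in \eqref{eq:Au}, and use \eqref{eq:inverse} with $F=\pd_\theta^ku$.

In either case $\|\Gamma^\alpha u\|_q$ is bounded by $|v|_{k,q}$ plus the $L^q$ norms of terms
of the form \eqref{eq:Leibniz}, each of which contains $u$ or a derivative of $u$ as a factor.
A derivative of $u$ of order $k$ occurs only with a further factor $u$. Such terms are
absorbed by \eqref{eq:usmall}.

For $k\le10$ there is no high factor, and the induction gives
$$|u|_{k,\infty}\lesssim|v|_{k,\infty}\le\mu/s\,,\quad |u|_{k,2}\lesssim|v|_{k,2}\,.$$
For $10<k\le20$, a term with a high derivative of $h$ is bounded by
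$$C\sigma\cdot sH_k\cdot|u|_{10,\infty}\lesssim\mu H_k\,\sigma\,.$$
In every other term we put the derivative of $u$ of highest order in $L^q$, and the remaining
factors in $L^\infty$. Such a term is $O(|u|_{k-1,q})$. Therefore
$|u|_{k,q}\lesssim|v|_{k,q}+H_k$. The bounds for $u_x$ follow in the same way from
$u_x=v-\tau u+cu^2$.

Now let $\pd$ be $\pd_s$ or $s^{-1}\pd_\theta$. By \eqref{eq:Au},
$$A\,\pd u=\pd v+c\,u\,\pd u+c\,\sigma u\,\pd h\,,\quad
(\pd u,\sigma)=-(u,\sigma\tau)\,\pd h\,,$$
where the two functions $c$ are different. We repeat the induction with $\pd u$ in place of
$u$. The term $cu\,\Gamma^\alpha\pd u$ is again absorbed by \eqref{eq:usmall}.

For $k\le10$, the terms containing $\pd h$ are $O(H_{10}|u|_{10,\infty})$. This gives
$|\pd u|_{10,\infty}\lesssim|\bv|_{10,\infty}$. For general $k$, the terms containing $\pd h$,
a high derivative of $h$, or a high derivative of $u$ are $O(H_k+|u|_{k,q})$ in $L^q$, by
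\eqref{eq:hj} and the low order bounds. The others are $O(|\pd u|_{k-1,q})$. Hence
$|\pd u|_{k,q}\lesssim|\bv|_{k,q}+H_k$, and \eqref{eq:u-est} is proved.
\end{proof}

\begin{proof}[Proof of \eqref{eq:N2}--\eqref{eq:G}]
Let $\Xi=(\bu,\sigma\bh)$. By \eqref{eq:u-est} and \eqref{eq:hj},
\begin{equation}
\label{eq:Xi}
|\Xi|_{10,\infty}\lesssim\mu/s\,,\quad |\Xi|_{k,2}\lesssim E_k\,,\quad
|\Xi|_{k,\infty}\lesssim D_k\,.
\end{equation}
We have $\sin\frac\phi2=\sigma\cos\frac u2-\tau\sin\frac u2$ and
$\pd\phi=\pd u-2\sigma\,\pd h$. Together with \eqref{eq:Au}, this shows that $\cN$ is a finite
sum of terms
$$c\,\sigma\,\xi_1\xi_2\quad\text{and}\quad c\,u\,\xi_1\xi_2\,,$$
where $\xi_1$ and $\xi_2$ are components of $\Xi$. We apply $\Gamma^\alpha$ with
$|\alpha|\le k$ and distinguish two cases.

If a high derivative of $h$ is present, the term is bounded by
$$C\sigma\cdot sH_k\cdot(\mu/s)^2\,.$$
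This is acceptable in both \eqref{eq:N2} and \eqref{eq:N1}.

Otherwise the term is a bounded coefficient times at least two derivatives of components of
$\Xi$, of which at most one is high. Putting a factor of highest order in $L^2$ and the others
in $L^\infty$ gives the bound $\mu s^{-1}E_k$ in $L^2$. For the $L^1$ norm, we put a factor of
highest order in $L^\infty$. If the coefficient contains $\sigma$, we obtain $\mu s^{-1}D_k$. If
it does not, there are at least three factors. We put two of the remaining ones in $L^2$ and
obtain $D_kE_k^2$. This proves \eqref{eq:N1} and the part of \eqref{eq:N2} concerning $\cN$.

Finally, by \eqref{eq:h}, the function $(8-p)\cG$ is a finite sum of integrals
$$\int_\R c\,\sigma\,\zeta_1\zeta_2\,dx\,.$$
Here $\zeta_1$ is a component of $\bu$, and $\zeta_2$ is a component of $\bu$, a component of
$\bh$, or a product of two components of $\bh$. Also $p=\int_\R c\,\sigma u\,dx$. By
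\eqref{eq:u-est} and \eqref{eq:hj}, we have $|\pd_\theta^jp|\lesssim\mu/s$ for $j\le10$, and
$|\pd_\theta^jp|\lesssim E_k$ for $j\le k$.

If at most $10$ derivatives are applied to $\cG$, all factors are low. Every term is then
$O(\mu s^{-1}|\bu|_{10,\infty})$, and \eqref{eq:G} follows from \eqref{eq:u-est}. If $j\le k$
derivatives are applied, a term with a high derivative of $h$ is $O(sH_k\mu^2s^{-2})$, and a term
with a high derivative of $p$ is $O(E_k\mu^2s^{-2})$. In each of the other terms, a derivative of
$\bu$ or $\bh$ of highest order contributes $O(E_k)$, by the Cauchy--Schwarz inequality with the
weight $\sigma$. At least one further factor contributes $O(\mu/s)$. This proves the remaining
part of \eqref{eq:N2}.
\end{proof}

\end{document}
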